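\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Abn}{\mathrm{Abn}}
\newcommand{\ex}{\mathrm e}
\newcommand{\g}{\mathfrak g}
\newcommand{\f}{\mathfrak f}
\newcommand{\CC}{\mathcal C}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}

\title{Stratified groups filled by abnormal extremals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a stratified nilpotent Lie group of step $3$ in which every point is joined to the identity by an abnormal extremal. The same happens in a group of rank $2$, and in the free groups of large step and sufficiently large rank. Thus the Sard conjecture fails in Carnot groups, both in the lowest possible step and in the lowest possible rank.
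\end{abstract}

\maketitle

\section{Introduction}

We prove that the abnormal extremals issuing from one point can fill a whole stratified nilpotent Lie group (Carnot group). The end-point mapping of such a group has no regular values.

\medskip

Let $G$ be a stratified group with Lie algebra $\g=\g_1\oplus\cdots\oplus\g_s$, step $s$ and rank $r=\dim\g_1$. A Lipschitz horizontal curve $g:[0,1]\to G$ starting at the identity is an \emph{abnormal extremal} if it is a critical point of the end-point mapping. Le Donne, Leonardi, Monti and Vittone \cite[Theorem 1.2]{LLMV} characterized these curves by the vanishing of a family of \emph{extremal polynomials}. In the coordinate-free form of \cite{LMOPV}, the condition is that there exists a nonzero $\lambda\in\g^*$ such that
\begin{equation}\label{abn}
\lambda\big(\Ad_{g(t)}X\big)=0\quad\text{for all $t\in[0,1]$ and $X\in\g_1$.}
\end{equation}
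We denote by $\Abn(G)$ the set of end-points of abnormal extremals.

By \eqref{abn}, each abnormal extremal lies in a proper algebraic set that depends on $\lambda$. In the free group of rank $2$ and step $4$ the covector can be eliminated, and $\Abn(G)$ lies in a single algebraic hypersurface \cite[Section 4]{LLMV}. It is suggested there that the elimination should succeed in every nonrigid group. The Sard conjecture asserts that $\Abn(G)$ has measure zero, and a weaker question is whether $\Abn(G)\neq G$; see \cite[Section 10.2]{M} and \cite[Problem III]{A}. All three statements are false.

\begin{teo}\label{T1}
There exists a stratified group $G$ of step $3$ such that $\Abn(G)=G$.
\end{teo}

The phenomenon also occurs in the free group $F_{r,s}$ of rank $r$ and step $s$.

\begin{teo}\label{T2}
For every $s\geq 30000$ there exists $r_0(s)$ such that $\Abn(F_{r,s})=F_{r,s}$ for all $r\geq r_0(s)$.
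\end{teo}

Recall that an abnormal extremal is a \emph{Goh extremal} if \eqref{abn} also holds for $X\in\g_2$.

\begin{teo}\label{T3}
There exists a stratified group $G$ of rank $2$ such that $\Abn(G)=G$. In fact, every point of $G$ is the end-point of a Goh extremal.
\end{teo}

If $\Abn(G)=G$, the same holds for $G\times H$, for any stratified group $H$. Hence there are examples of every step $s\geq3$, examples of every rank $r\geq2$, and nonrigid examples such as $G\times\R$. These ranges are optimal, because the conjecture is true in step at most $2$, see \cite{AGL,LMOPV}.

The conjecture is also known for groups of rank $2$ and step $4$ and of rank $3$ and step $3$ \cite{BV}, for filiform groups \cite{BNV}, and for metabelian groups of rank $2$ \cite{LLNPR}. Since groups of step $3$ are metabelian, Theorems \ref{T1} and \ref{T3} show that neither hypothesis of the last result can be dropped. In every stratified group, the conjecture holds if one restricts to suitable piecewise analytic controls \cite{LRT1}. Our curves have infinitely many analytic pieces.

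The closest earlier work concerns smooth distributions. Lerario, Rizzi and Tiberio \cite{LRT2} found a distribution on $\R^4$ whose end-point mapping has no regular values. Wang and Zelenko \cite{WZ} gave an equiregular example in dimension $9$, and announced one with constant nilpotentization. The examples in both papers are built from a compactly supported smooth coefficient, and the real-analytic case and the case of Carnot groups are left open in \cite{LRT2}.

Our proofs have two ingredients. The first is a pencil of polynomial $1$-forms in which \emph{every} member has a closed critical curve along which the other members have nonzero integral. The curve consists of infinitely many small loops, selected by the digits of the parameter of the pencil. This use of digits goes back to Kupka \cite{K}. It was introduced for end-point mappings in \cite{LRT2}, together with the scheme of closed loops followed by a final arc. Here the small scales have to be generated by the abnormal dynamics, since they cannot be written into a coefficient. The second ingredient is a coupling of many copies of the pencil, such that the covector has more free coefficients than the target point imposes linear conditions. A count of unknowns and equations was used by Hakavuori \cite{H} for a different purpose, to make a given curve abnormal.

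In Section \ref{S2}, we give a sufficient condition for \eqref{abn}. Theorem \ref{T1} is proved in Sections \ref{S3} and \ref{S4}, Theorem \ref{T2} in Sections \ref{S5} and \ref{S6}, and Theorem \ref{T3} in Section \ref{S7}.

Our groups are very large and the constants are not optimized. We do not settle the conjecture for the families $F_{r,3}$ and $F_{2,s}$. Nor do we address its version for length minimizing abnormal extremals, whose end-points are known to form a nowhere dense set \cite{A2,RT}.

\section{Extremal polynomials and line integrals}\label{S2}

Let $V=\g_1$. A \emph{path} is a Lipschitz curve $\gamma$ in $V$ starting at $0$, considered up to parametrization. It has a unique horizontal lift $g(t)$ starting at the identity, whose end-point we denote by $[\gamma]$. Concatenation of paths corresponds to the product of end-points, reversal to the inverse, and multiplication by a scalar to a dilation. A path is abnormal if its lift is.

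Let $F=F_{r,s}$, with Lie algebra $\f=\f_1\oplus\cdots\oplus\f_s$. For $j\leq s$, the polynomials on $F$ of homogeneous degree at most $j$, evaluated at $[\gamma]$, are precisely the linear combinations of iterated integrals of $\gamma$ of length at most $j$; see \cite{C}.

Let $u=(u_i)$ be finitely many homogeneous polynomials on $F$ of positive degree. Let $\omega$ be a polynomial $1$-form in the variables $u_i$ that vanishes at $u=0$. Assume that $\omega$ has degree at most $s$ when $u_i$ and $du_i$ are given the degree of $u_i$. Writing $u(t)=u(g(t))$, the formula
\[
\Lambda([\gamma])=\int_0^1\omega(\dot u)\,dt
\]
then defines a polynomial on $F$, that we denote by $\Lambda=\int\omega$. Let $\lambda\in\f^*$ be its differential at the identity. Along a path, we define the \emph{momenta}
\[
p_i(t)=\int_0^t d\omega\big(\partial_{u_i},\dot u\big)\,d\tau .
\]
For $\xi\in\f$, let $\xi^R$ be the corresponding right invariant vector field. We say that $u_i$ is \emph{frozen} at time $t$ if
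\[
Xu_i(g(t))=0\ \text{ for all }X\in V,\qquad \frac{d}{dt}\,\xi^Ru_i(g(t))=0\ \text{ for all }\xi\in\f,
\]
where $X$ acts as a left invariant vector field.

\begin{lemma}\label{crit}
Assume that, for every $i$ and almost every $t$, either $p_i(t)=0$ or $u_i$ is frozen at time $t$. Then \eqref{abn} holds.
\end{lemma}

\begin{proof}
Fix $t$ and $X\in V$, and let $\xi=\Ad_{g(t)}X$ and $\alpha=u^*\omega$. The point $\exp(\varepsilon\xi)$ is reached by following $g|_{[0,t]}$, then the line in direction $X$ for time $\varepsilon$, and then $\exp(\varepsilon\xi)\,g|_{[0,t]}$ backwards. We differentiate $\Lambda(\exp(\varepsilon\xi))$ at $\varepsilon=0$ by Cartan's formula. The boundary terms cancel, because $\xi^R=X$ at $g(t)$ and $\alpha=0$ at the identity. Hence
\[
\begin{split}
\lambda(\xi)&=-\int_0^t d\alpha(\xi^R,\dot g)\,d\tau=-\sum_i\int_0^t\xi^Ru_i(g)\,\dot p_i\,d\tau\\
&=\sum_i\Big(\int_0^tp_i\,\frac{d}{d\tau}\xi^Ru_i(g)\,d\tau-p_i(t)\,Xu_i(g(t))\Big).
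\end{split}
\]
This vanishes for almost every $t$, and thus for every $t$ by continuity.
\end{proof}

When the $u_i$ are linear coordinates on $V$, we call a path \emph{characteristic} for $\omega$ if $d\omega(\dot\gamma,\cdot)=0$ almost everywhere. In this case all momenta vanish and Lemma \ref{crit} applies.

\section{Spiral-like characteristic loops}\label{S3}

On $E=\R^9$ we use coordinates $\zeta=(\zeta_1,\zeta_2)$, $z$, and $x_\nu,y_\nu,\tau_\nu$ for $\nu=0,1$. Let $\alpha=(\log2)/(6\pi)$ and $\ell=\zeta_1-\alpha\zeta_2$, and define
\[
\begin{split}
\theta&=\zeta_1d\zeta_1+\zeta_2d\zeta_2-\alpha(\zeta_1d\zeta_2-\zeta_2d\zeta_1),\\
\eta_\nu&=(x_\nu^2+y_\nu^2-2\ell x_\nu)\,d\tau_\nu-2\ell x_\nu\,dy_\nu .
\end{split}
\]
The $1$-forms $\omega_0=z\theta+\eta_0$ and $\omega_1=\eta_1$ have homogeneous quadratic coefficients.

\begin{prop}\label{spiral}
For every $\mu\in\R^2$ there exist a nonzero $c\in\R^2$ and a closed path $\gamma$ in $E$, characteristic for $c_0\omega_0+c_1\omega_1$, such that
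\[
\int_\gamma\omega_\nu=\mu_\nu\quad(\nu=0,1),\qquad \int\gamma\wedge d\gamma=0 .
\]
\end{prop}

\begin{proof}
Multiplying a path by $a\in\R$ multiplies both integrals by $a^3$. Following a closed path $\gamma$ by the reversal of $-\gamma$ doubles them and cancels $\int\gamma\wedge d\gamma$. Both operations preserve characteristic paths. It is thus enough to obtain one nonzero pair of integrals on each line through the origin of $\R^2$.

A path in the subspace $x_1=y_1=\tau_1=0$ is characteristic for $\omega_1$, and $\omega_1$ vanishes along it. As $\omega_0$ is not closed on this subspace, we obtain the line $\mu_1=0$.

Now let $c=(1,b)$ with $b\in\R$. We construct a closed characteristic path with integrals $(2\pi b,-2\pi)$. In polar coordinates $\zeta=\rho\ex^{i\vartheta}$ we have
\[
z\theta=Z\,d(\log\rho-\alpha\vartheta),\qquad\text{where } Z=z\rho^2 .
\]
We use two kinds of arcs.

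Along a \emph{spiral arc}, $\zeta$ moves on the curve $\rho=\ex^{\alpha\vartheta}$, the quantities $Z,\tau_0,\tau_1$ are constant, and $x_\nu=y_\nu=0$ for both $\nu$. The arc is characteristic for each of $z\theta,\eta_0,\eta_1$, and these forms vanish along it. The spiral crosses the positive $\zeta_1$-axis at the radii $\rho_j=2^{-j/3}$.

Along a \emph{turn of type $\nu$}, the point $\zeta=(\rho,0)$ is fixed, so that $\ell=\rho>0$ and $\theta=\rho\,d\ell$. For $t\in[0,2\pi]$, we let
\[
x_\nu=\rho(1-\cos t),\quad y_\nu=-\rho\sin t,\quad\dot\tau_\nu=\rho,\quad\dot z=-2c_\nu x_\nu^2/\rho ,
\]
while $x_{1-\nu}=y_{1-\nu}=0$ and $\tau_{1-\nu}$ is constant. Then $x_\nu^2+y_\nu^2-2\ell x_\nu=0$, $\dot x_\nu=-y_\nu$ and $\dot y_\nu=x_\nu-\rho$. These relations give
\[
d\eta_\nu(\dot\gamma,\cdot)=2x_\nu^2\,d\ell,\qquad d\eta_{1-\nu}(\dot\gamma,\cdot)=0,\qquad d(z\theta)(\dot\gamma,\cdot)=\dot z\rho\,d\ell .
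\]
So the turn is characteristic for $\omega_0+b\omega_1$. It changes $Z$ by $-6\pi c_\nu\rho^3$. It contributes $-2\pi\rho^3$ to the integral of $\omega_\nu$ and nothing to that of $\omega_{1-\nu}$.

Write $-b=\sum_{j\geq0}n_j2^{-j}$, with $n_0\in\Z$ and $n_j\in\{0,1\}$ for $j\geq1$. Starting from the origin, follow the spiral with $Z=0$ up to $\zeta=(1,0)$, and make one turn of type $1$. Then, for $j=0,1,2,\ldots$, make $n_j$ turns of type $0$ at radius $\rho_j$ (backwards, if $n_j<0$) and follow the spiral to radius $\rho_{j+1}$. After the turns at radius $\rho_j$, we have
\[
Z=-6\pi\Big(b+\sum_{i\leq j}n_i2^{-i}\Big)=O(2^{-j}).
\]
Hence $z=O(\rho_j)$, and stage $j$ has length $O(\rho_j)$. The curve has finite length and converges to a point of the $(\tau_0,\tau_1)$-plane. At the points of this plane $\omega_\nu$ and $d\omega_\nu$ vanish, so we can close the path with a segment. The two integrals are $-2\pi\sum_jn_j2^{-j}=2\pi b$ and $-2\pi$.
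\end{proof}

\section{The abnormal set in a group of step 3}\label{S4}

Let $N=514$ and $Q=\{1,\ldots,N\}^3$. A \emph{line} is a subset of $Q$ obtained by fixing two coordinates. For $a\in Q$ and $j\in\Z/3\Z$, let $L_j(a)$ be the line through $a$ along which the $j$-th coordinate varies. For each of the $3N^2$ lines $L$ we take a copy $E_L$ of $E$, and we let
\[
V=\bigoplus_LE_L,\qquad r=\dim V=27N^2 .
\]
Choose trilinear forms $C_\nu$ on $E$ with $\omega_\nu=C_\nu(x,x,dx)$. Denoting by $x^L$ the components of $x\in V$, we define
\[
\omega_{a,\nu}=\sum_{j\in\Z/3\Z}C_\nu\big(x^{L_j(a)},x^{L_{j+1}(a)},dx^{L_{j+2}(a)}\big),\qquad a\in Q,\ \nu=0,1 .
\]
Each term takes one argument from each of the three lines through $a$. Therefore, if $W$ is the sum of the spaces $E_L$ over some set of lines, we have the following.
\begin{itemize}
\item[(a)] If the set contains at most one line through $a$, then every path in $W$ is characteristic for $\omega_{a,\nu}$, and this form vanishes along it.
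\item[(b)] If the set contains exactly two lines through $a$, and $L$ is the third one, then $d\omega_{a,\nu}(x)(v,\cdot)\in E_L^*$ for all $x,v\in W$.
\end{itemize}

Let $F=F_{r,3}$ and $\Lambda_{a,\nu}=\int\omega_{a,\nu}$. These polynomials are additive on the center $\exp\f_3$. Let $K\subset\exp\f_3$ be their common kernel, and let
\[
G=F/K .
\]

\begin{lemma}\label{diag}
For every $a\in Q$ and $\mu\in\R^2$ there exist a nonzero $c\in\R^2$ and a path $\gamma_a$ such that $[\gamma_a]\in\exp\f_3$ and $\Lambda_{a',\nu}([\gamma_a])=\delta_{aa'}\mu_\nu$. Moreover, $\gamma_a$ is characteristic for $c_0\omega_{a,0}+c_1\omega_{a,1}$ and for all $\omega_{a',\nu}$ with $a'\neq a$.
\end{lemma}

\begin{proof}
Let $c$ and $\gamma$ be given by Proposition \ref{spiral} for $\mu/3$, and let $\gamma_a=(\gamma,\gamma,\gamma)$ in the sum of the three spaces $E_{L_j(a)}$. This path is closed and has $\int\gamma_a\wedge d\gamma_a=0$, so it ends in $\exp\f_3$. The claims for $a'\neq a$ follow from (a).

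On the diagonal, $\omega_{a,\nu}$ restricts to $3\omega_\nu$. This gives the integrals, and it shows that the covector $\sum_\nu c_\nu d\omega_{a,\nu}(\dot\gamma_a,\cdot)$ vanishes on diagonal vectors. The covector is invariant under cyclic permutations of the three spaces, so it is zero.
\end{proof}

In particular, the $\Lambda_{a,\nu}$ are linearly independent on $\f_3$. Thus $G$ is a stratified group of rank $27N^2$ and step $3$, whose third layer has dimension $2N^3$.

\begin{proof}[Proof of Theorem \ref{T1}]
Let $g\in F$, let $x\in V$ be its first layer component, and let $A\in\f_2=\bigwedge^2V$ be the second layer component of $g\exp(-x)$. We claim that $A$ is a sum of terms $v\wedge w$ of the following two kinds:
\begin{itemize}
\item[(i)] any number of terms with $v\in E_L$ and $w\in E_{L'}$, where the lines $L,L'$ are equal or disjoint;
\item[(ii)] for each line $L$, of direction $j$ say, nine terms with
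\[
v\in\bigoplus_{a\in L}E_{L_{j+1}(a)},\qquad w\in\bigoplus_{a\in L}E_{L_{j+2}(a)} .
\]
\end{itemize}
Indeed, write the component of $A$ in $E_{L_{j+1}(a)}\wedge E_{L_{j+2}(a)}$ as $\sum_{i=1}^9v_{a,i}\wedge w_{a,i}$, and take $v=\sum_{a\in L}v_{a,i}$ and $w=\sum_{a\in L}w_{a,i}$. For distinct $a,a'\in L$, the lines $L_{j+1}(a)$ and $L_{j+2}(a')$ are disjoint. Hence the remainder is a sum of terms of kind (i).

Let $\sigma$ be the path that runs around the parallelogram spanned by $v$ and $w$, for each of these terms, and then follows the segment from $0$ to $x$. Then $h=g[\sigma]^{-1}$ belongs to $\exp\f_3$. For each $a\in Q$, let $c_a$ and $\gamma_a$ be given by Lemma \ref{diag} for $\mu_\nu=\Lambda_{a,\nu}(h)$. The concatenation $\gamma$ of all the $\gamma_a$, followed by $\sigma$, ends in $gK$.

We look for real numbers $\varkappa_a$, not all zero, such that $\gamma$ is characteristic for
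\[
\omega=\sum_{a\in Q}\varkappa_a\,(c_{a,0}\,\omega_{a,0}+c_{a,1}\,\omega_{a,1}).
\]
All pieces of $\gamma$ but the last are closed, so we can examine them separately. The paths $\gamma_a$ impose no condition, and neither do the parallelograms of kind (i), by (a).

For a parallelogram of kind (ii), only the points of $L$ belong to two of the lines involved. By (a) and (b), we have $d\omega(v)(v,\cdot)=d\omega(w)(w,\cdot)=0$, while $d\omega(v)(w,\cdot)$ and $d\omega(w)(v,\cdot)$ belong to $E_L^*$. The coefficients of $d\omega$ are linear, so the parallelogram is characteristic when these two covectors vanish. This amounts to $18$ linear equations.

The final segment is characteristic when $d\omega(x)(x,\cdot)=0$, which amounts to $27N^2$ equations. In total there are
\[
18\cdot9\cdot3N^2+27N^2=513N^2<N^3
\]
homogeneous linear equations in the $N^3$ unknowns $\varkappa_a$. Choose a nonzero solution. The differential $\lambda$ of $\int\omega$ at the identity is nonzero on $\f_3$ and vanishes on the Lie algebra of $K$. It descends to a nonzero covector on $G$, and by Lemma \ref{crit} the path $\gamma$ is abnormal in $G$.
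\end{proof}

\section{Polygonal loops for a pencil of 2-forms}\label{S5}

In free groups we replace Proposition \ref{spiral} with a piecewise linear analogue.

\begin{prop}\label{poly}
There exist constant $2$-forms $\Omega_0,\Omega_1$ on $\R^{16}$ with the following property. For every $\mu\in\R^2$ there are a nonzero $c\in\R^2$ and a closed path $q$ in $\R^{16}$, consisting of countably many segments parallel to the coordinate axes, such that:
\begin{itemize}
\item[(i)] the lengths $\delta_j$ of the segments satisfy $\sum_j\delta_j^{\,\varepsilon}<\infty$ for all $\varepsilon>0$;
\item[(ii)] $(c_0\Omega_0+c_1\Omega_1)(q,\ex_l)=0$ along each segment parallel to $\ex_l$;
\item[(iii)] $\frac12\int\Omega_\nu(q,dq)=\mu_\nu$ for $\nu=0,1$.
\end{itemize}
\end{prop}

\begin{proof}
Write $q=(v,v',\tau_0,\ldots,\tau_5)\in(\R^2)^8$. For $b\in\R$, let $U_b=\left(\begin{smallmatrix}1&0\\b&1\end{smallmatrix}\right)$ and
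\[
M_0=I,\quad M_1=\mathrm{diag}(2,\tfrac12),\quad M_2=M_1^{-1},\quad M_3=U_1,\quad M_4=U_{-1},\quad M_5=U_b .
\]
We define $\Omega_0$ and $\Omega_1$ by
\[
(\Omega_0+b\Omega_1)(q,\tilde q)=\sum_{j=0}^5\big(\det(v'-M_jv,\tilde\tau_j)-\det(\tilde v'-M_j\tilde v,\tau_j)\big).
\]
Then $\Omega_1=dv^1\wedge d\tau_5^1$, where superscripts denote components. By scaling and reversal, it is again enough to reach each line through the origin of $\R^2$. For the line $\mu_1=0$, take $c=(0,1)$ and a rectangle in the variables $(v')^1$ and $\tau_0^2$.

Now let $c=(1,b)$. Since $\det M_j=1$, condition (ii) allows us to move
\begin{itemize}
\item $\tau_j$, when $v'=M_jv$;
\item $v'$, when $P':=\sum_j\tau_j=0$;
\item $v$, when $P:=\sum_jM_j^{-1}\tau_j=0$.
\end{itemize}

We define a sequence $a_{n+1}=M_{j_n}a_n$ in $\R^2$, $n\in\Z$. Let $a_n=(2^n,0)$ for $n\leq0$ and $a_1=M_5a_0=(1,b)$. Next, apply $M_3$ or $M_4$ until the slope belongs to $[0,1)$. From then on, alternately apply $M_2$, which halves the first component and multiplies the slope by $4$, and $M_4$ at most three times, to bring the slope back to $[0,1)$. The sequence tends to $0$ exponentially as $n\to\pm\infty$.

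At the beginning of stage $n$ we have $v=v'=a_n$, $P'=0$ and $P=-a_n$. The stage consists of four allowed moves, each made of two segments. First, move $v'$ to $a_{n+1}$. Second, add $a_{n+1}$ to $\tau_{j_n}$, after which $P=0$ and $P'=a_{n+1}$. Third, move $v$ to $a_{n+1}$. Fourth, subtract $a_{n+1}$ from $\tau_0$, after which $P'=0$ and $P=-a_{n+1}$.

Starting from the origin at $n=-\infty$, we obtain a path that converges to a point with $v=v'=0$. There all the $\tau_j$ can move, and we return to the origin with finitely many segments. Properties (i) and (ii) hold. We have $\frac12\int\Omega_1(q,dq)=\int v^1d\tau_5^1=1$, as only stage $0$ contributes. By (ii), the pair of integrals is then $(-b,1)$.
\end{proof}

\section{The abnormal set in free groups}\label{S6}

Let $F=F_{r,s}$, and let $X_1,\ldots,X_r$ be a basis of $V=\f_1$, with coordinates $y_1,\ldots,y_r$. We call the $X_j$ \emph{letters}. A \emph{staircase} is a finite concatenation of segments parallel to letters. Every point of the subgroup generated by some letters is the end-point of a staircase in these letters.

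Let $Y:\R\to V$ be the polynomial curve of degree less than $r$ such that $Y(-j)=X_j$ for $j=1,\ldots,r$. A path is \emph{admissible} if
\begin{equation}\label{adm}
\gamma(t)=\int_0^tY(x_1)\,dx_2
\end{equation}
for some Lipschitz plane curve $(x_1,x_2)$ with $x_1(0)=x_1(1)=0$. Staircases are admissible, and admissibility is preserved by concatenation, reversal and scaling. We prove the following stronger form of Theorem \ref{T2}.

\begin{teo}\label{free}
If $s\geq30000$ and $r\geq r_0(s)$, every point of $F_{r,s}$ is the end-point of an admissible abnormal path.
\end{teo}

We first define the covectors that we shall use, and then prove four lemmas. We fix the constants
\[
D=122,\qquad m=2D+7,\qquad C=1600,\qquad k=\lfloor(s-2D)/4\rfloor .
\]
Thus $k\geq4C+2$ and $s-3\leq4k+2D\leq s$. We write $\f_{>j}=\f_{j+1}\oplus\cdots\oplus\f_s$ and $F_{>j}=\exp\f_{>j}$. We divide the letters into consecutive \emph{blocks} of four, numbered $0,1,\ldots,n$, with at most three letters left over.

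\medskip
\emph{The polynomials $w_i$.} Let $X_a,X_b,X_c,X_d$ be the letters of a block $i\geq1$, and define
\[
A_i=\int y_ady_b-y_bdy_a,\qquad A_i'=\int y_cdy_d-y_ddy_c,\qquad w_i=\int A_idA_i'-A_i'dA_i .
\]
The polynomial $w_i$ has degree one in each letter of block $i$ and does not depend on the other letters. Let $K_i$ be the multiple of $[[X_a,X_b],[X_c,X_d]]$ such that $w_i(\exp K_i)=1$. It is central modulo $\f_{>4}$. Left or right multiplication by $\exp(\tau K_i)$ adds $\tau$ to $w_i$ and does not change the other $w_j$. We let
\[
\Phi(w)=\exp(w_1K_1)\cdots\exp(w_nK_n),\qquad w\in\R^n .
\]
For $T\subset\{1,\ldots,n\}$, we let $w^T=\prod_{i\in T}w_i$, and we denote by $K^T$ the product of the operators $\ad K_i$, $i\in T$, in increasing order. Thus $K^T$ is the coefficient of $w^T$ in $\Ad_{\Phi(w)}$.

\medskip
\emph{The polynomials $q_l$.} Let $\chi(x)=\prod_{j=5}^r(x+j)$ and $\Gamma(x)=(1,x,x^2,x^3)$. Define the linear map $\pi:V\to\R^4$ by $\pi X_j=\chi(-j)\Gamma(-j)$. It kills the letters outside block $0$, and $\pi Y(x)=\chi(x)\Gamma(x)$ by interpolation. On $\R^4$, with coordinates $z_0,\ldots,z_3$, we define for $l=1,\ldots,16$
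\[
\begin{split}
f_l&=(l+1)(z_0z_3-z_1z_2)^2-(l+2)^2(z_0z_2-z_1^2)(z_1z_3-z_2^2),\\
\beta_l&=\Big(\prod_{j\neq l}f_j^2\Big)(z_0dz_1-z_1dz_0).
\end{split}
\]
The polynomial $q_l=\int\pi^*\beta_l$ is homogeneous of degree $D$ and depends only on block $0$.

\medskip
\emph{The functionals $\Lambda_{T,\nu}$.} Let $u=(w,q)$. For $h\in F_{>2}$ and $g\in F$ we have $u(hg)=u(h)+u(g)$. Hence
\[
M=\{h\in F_{>2}:u(h)=0\}
\]
is a subgroup containing $F_{>D}$, and $u$ is invariant under left multiplication by $M$. Let $\mathfrak m$ be its Lie algebra. With the forms of Proposition \ref{poly}, we now let
\[
\omega_\nu=\tfrac12\Omega_\nu(q,dq),\qquad\Lambda_{T,\nu}=\int w^T\omega_\nu\quad(|T|\leq k).
\]
These polynomials are additive on $M$, and we regard them as linear functionals on $\mathfrak m$.

Suppose that $\sigma\in\f_{>D}$ contains no letter of the blocks in $T'\subset\{1,\ldots,n\}$. Then
\begin{equation}\label{strip}
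\Lambda_{T,\nu}(K^{T'}\sigma)=
\begin{cases}\Lambda_{T\setminus T',\nu}(\sigma)&\text{if }T'\subset T,\\0&\text{otherwise.}\end{cases}
\end{equation}
To see this, take $w$ supported in $T'$. Follow a staircase in the blocks of $T'$ ending at $\Phi(w)$, then a staircase in the letters of $\sigma$ ending at $\exp\sigma$, and then the first staircase backwards. Only the middle part contributes to the integral, so $\Lambda_{T,\nu}(\Ad_{\Phi(w)}\sigma)=w^{T\cap T'}\Lambda_{T\setminus T',\nu}(\sigma)$. Now take the coefficient of $w^{T'}$.

\medskip
\emph{The covectors.} Let $\CC$ be a maximal family of $k$-element subsets of $\{1,\ldots,n\}$ whose pairwise intersections have at most $C$ elements. By maximality (the Gilbert--Varshamov argument), for large $n$ we have
\begin{equation}\label{code}
|\CC|\geq\binom nk\binom k{C+1}^{-1}\binom n{k-C-1}^{-1}\geq\varepsilon(s)\,n^{C+1},\qquad\varepsilon(s)>0 .
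\end{equation}
Given $\varkappa_S\in\R$ and $c_S\in\R^2$ for $S\in\CC$, we apply Section \ref{S2} to the form
\[
\omega=\phi_0\omega_0+\phi_1\omega_1,\qquad\phi_\nu(w)=\sum_{S\in\CC}\varkappa_Sc_{S,\nu}w^S .
\]
The momenta $p_i$ of $w_i$ and $p_l'$ of $q_l$ satisfy
\begin{equation}\label{mom}
\dot p_i=\sum_\nu\partial_i\phi_\nu\,\omega_\nu(\dot q),\qquad
\dot p_l'=\sum_\nu\big(\phi_\nu\,\Omega_\nu(\ex_l,\dot q)-\dot\phi_\nu\,\omega_\nu(\ex_l)\big).
\end{equation}

A \emph{good loop} is an admissible path that ends in $M$, satisfies the hypothesis of Lemma \ref{crit}, and has zero momenta at the final time. A staircase is \emph{quiet} if, at almost every time, either $q=\dot q=0$ or the support of $w$ omits at least two elements of each $S\in\CC$. Along a quiet staircase all momenta vanish, whatever $\varkappa$ and $c$ are.

Good loops are stable under concatenation, reversal and scaling, because $u$ is left $M$-invariant and $\omega$ is homogeneous. The same is true of quiet staircases ending in $M$. In both cases the end-points form a dilation invariant subgroup of $M$. Such a subgroup is arcwise connected, and hence a connected Lie subgroup by Yamabe's theorem \cite{Y}. We denote the two Lie algebras by $\mathfrak a$ and $\mathfrak s$, respectively. Then $\mathfrak s\subset\mathfrak a\subset\mathfrak m$. The algebra $\mathfrak s$ does not depend on $\varkappa$ and $c$, and $\Lambda_{S,\nu}=0$ on $\mathfrak s$ for $S\in\CC$.

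\begin{lemma}\label{run}
The functionals $\Lambda_{\emptyset,0},\Lambda_{\emptyset,1}$ are linearly independent on $\mathfrak m$. For every $S\in\CC$ and $\mu\in\R^2$ there exist a nonzero $c\in\R^2$ and a path ending at a point $h_S\in M$ with
\[
\Lambda_{S',\nu}(h_S)=\delta_{SS'}\mu_\nu,\qquad S'\in\CC,
\]
which is a good loop whenever $c_S=c$.
\end{lemma}

\begin{proof}
For $z=a\Gamma(x)+b\Gamma(x')$ we have
\[
(z_0z_2-z_1^2,\ z_0z_3-z_1z_2,\ z_1z_3-z_2^2)=ab(x-x')^2\,(1,\ x+x',\ xx').
\]
Let $\varepsilon>0$, and consider the plane of the points $a\Gamma(\varepsilon)+b\Gamma((l+1)\varepsilon)$. On it, $f_l=0$, and for $j\neq l$ the polynomial $f_j$ is a nonzero constant times $\varepsilon^6a^2b^2$. Hence $\beta_j$ vanishes together with its first derivatives at the points of the plane, for $j\neq l$. The form $\beta_l$ restricts to a nonzero constant times $\varepsilon^{181}(ab)^{60}(a\,db-b\,da)$.

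Let $(a(t),b(t))$ go once counterclockwise around $[0,2]^2$ and then four times clockwise around $[0,1]^2$. This curve encloses zero signed area, and the integral of $(ab)^{60}(a\,db-b\,da)$ along it is not zero. We call the path
\[
\varepsilon\,a(t)\frac{Y(\varepsilon)}{\chi(\varepsilon)}+\varepsilon\,b(t)\frac{Y((l+1)\varepsilon)}{\chi((l+1)\varepsilon)},
\]
or its reversal, a \emph{basic loop of index $l$}. It ends in $F_{>2}$, and it has the form \eqref{adm} for a plane curve of length $O(\varepsilon)$.

Suppose that a basic loop is started at a point of $F_{>2}$. Since the loop lies in a plane, each pair $(A_i,A_i')$ stays on a line through the origin, and so $w$ is constant. For $j\neq l$, the polynomial $q_j$ is constant and frozen. Indeed, $Xq_j$ is a value of $\beta_j$, and $\frac d{dt}\xi^Rq_j$ is a value of a first derivative of $\beta_j$, both at a point of the plane above. Finally, $q_l$ changes by a nonzero constant times $\pm\varepsilon^{303}$, and this increment can be prescribed.

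Take $c$ and the path of Proposition \ref{poly}, and replace each segment with the basic loop producing the same increment of $q$. By property (i), the resulting path $\gamma$ is admissible. It ends in $M$, and $\Lambda_{\emptyset,\nu}([\gamma])=\mu_\nu$ by (iii). This proves the first claim.

Let $\mathbf 1_S$ be the indicator vector of $S$. Follow a staircase in the blocks of $S$ ending at $\Phi(\mathbf 1_S)$, then $\gamma$, and then the staircase backwards. In the first and last parts we have $q=0$. In the middle part $w=\mathbf 1_S$, which gives the values of $\Lambda_{S',\nu}$. Assume that $c_S=c$, and let $\Omega=\varkappa_S(c_0\Omega_0+c_1\Omega_1)$. In the middle part, \eqref{mom} gives $\dot p_i=\frac12\Omega(q,\dot q)$ for $i\in S$, $\dot p_i=0$ for $i\notin S$, and $p_l'=\Omega(\ex_l,q)$. By (ii), we have $p_i=0$ throughout, and $p_l'=0$ along the basic loops of index $l$. Along the other basic loops $q_l$ is frozen. At the end $q=0$, so the loop is good.
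\end{proof}

\begin{lemma}\label{reach}
If $w(g)=0$, there is a staircase ending in $gF_{>m}$ along which at most $m$ of the $w_i$ are nonzero at any time. In particular, it is quiet.
\end{lemma}

\begin{proof}
Take any staircase ending at $g$. Each segment changes at most one $w_i$. After each segment, insert a staircase in block $i$ with end-point $\exp(\tau K_i)$, where $\tau$ is chosen to restore $w=0$. Modulo $F_{>4}$, the new end-point $g'$ equals $g\exp(\sum_i\tau_iK_i)$ for some numbers $\tau_i$. These vanish, because $w(g')=w(g)=0$. Thus $(g')^{-1}g\in F_{>4}$.

Modulo $F_{>m}$, this element is a product of exponentials of multiples of Lie monomials of degree between $5$ and $m$. Each factor is the end-point of a staircase in at most $m$ letters. This staircase moves at most $m$ of the $w_i$ and brings them back to $0$.
\end{proof}

For $J\subset\{1,\ldots,n\}$ with $|J|\leq C$, let $\mathfrak m_J$ be the span of the Lie monomials of degree in $(D,5C]$ that contain no letter of the blocks in $\{1,\ldots,n\}\setminus J$. Its dimension is bounded by an absolute constant.

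\begin{lemma}\label{dec}
Let $\xi\in\mathfrak m$ satisfy $\Lambda_{S,\nu}(\xi)=0$ for all $S\in\CC$ and $\nu=0,1$. Then
\[
\xi\equiv\sum_{S\in\CC}\ \sum_{|J|\leq C}K^{S\setminus J}\sigma_{S,J}\pmod{\mathfrak s},
\]
where $\sigma_{S,J}\in\mathfrak m_J$ and $\Lambda_{S\cap J,\nu}(\sigma_{S,J})=0$ for $\nu=0,1$.
\end{lemma}

\begin{proof}
Let $\mathfrak i=\f_{>m}$. By Lemma \ref{reach}, we have $\mathfrak m=\mathfrak s+\mathfrak i$. A staircase in at most $4k-5$ letters involves at most $k-2$ complete blocks, and so it is quiet. Hence $\f_j\subset\mathfrak s$ for $m<j\leq4k-5$. Since $s-m-1\leq4k-5$, it follows that $[\mathfrak i,\mathfrak i]\subset\mathfrak s$.

We first prove that
\begin{equation}\label{span}
\mathfrak i\subset\mathfrak s+\sum_{S,J}K^{S\setminus J}\mathfrak m_J .
\end{equation}
The ideal $\mathfrak i$ is spanned by the elements $\Ad_g\rho$, where $g\in F$ and $\rho$ is a Lie monomial of degree $m+1$. Let $\mathfrak n$ be the span of those with $w(g)=0$. It is invariant under $\ad\,\f_{>4}$. It is also invariant under rescaling of the single letters, so it is spanned by multihomogeneous elements. Every $g$ is of the form $\Phi(w)g_0$ with $w(g_0)=0$. Therefore $\mathfrak i$ is spanned by the elements
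\begin{equation}\label{word}
\ad K_{i_1}\cdots\ad K_{i_a}\,\eta,\qquad\eta\in\mathfrak n\ \text{multihomogeneous}.
\end{equation}
We argue by induction on $a$. Permuting the operators changes \eqref{word} by elements of the same form with fewer operators. Indeed, a commutator $[K_i,K_j]$ lies in $\f_{>4}$, and it can be moved to the right until it is absorbed by $\mathfrak n$. Let $T=\{i_1,\ldots,i_a\}$. There are two cases.

Assume that $|T\cap S|\leq k-m-3$ for all $S\in\CC$. Let $h=\exp(\tau_1K_{i_1})\cdots\exp(\tau_aK_{i_a})$, and let $w(g)=0$. Follow a staircase in the blocks of $T$ ending at $h$, then the staircase of Lemma \ref{reach} for $g$, then a staircase in the letters of $\rho$ ending at $\exp\rho$, and finally the first two backwards. At any time, the support of $w$ has at most $m+1$ elements outside $T$, so this staircase is quiet. The logarithm of its end-point is $\Ad_h\Ad_g\rho$ modulo $[\mathfrak i,\mathfrak i]$. Hence $\Ad_h\mathfrak n\subset\mathfrak s$. Differentiating in $\tau_1,\ldots,\tau_a$, we see that \eqref{word} belongs to $\mathfrak s$.

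Otherwise, for some $S\in\CC$ there is a set $T'\subset T\cap S$ with $k-m-2$ elements. Select one operator for each index in $T'$. If \eqref{word} is not zero, the remaining operators and $\eta$ have total degree at most $s-4(k-m-2)\leq1259$. Let $J$ consist of $S\setminus T'$ and of the blocks $i\geq1$ occurring in the remaining operators or in $\eta$. Then $|J|\leq m+2+1259\leq C$ and $S\setminus J\subset T'$. After a permutation of the operators, \eqref{word} takes the form $K^{S\setminus J}\sigma$, where $\sigma$ has degree at most $4C+1259$ and belongs to $\mathfrak m_J$. This proves \eqref{span}.

It remains to normalize the terms. The functionals $\Lambda_{\emptyset,\nu}$ are independent, homogeneous of degree $2D$, and depend only on block $0$. So there are $R_0,R_1\in\f_{2D}$, in the letters of block $0$, with $\Lambda_{\emptyset,\nu}(R_{\nu'})=\delta_{\nu\nu'}$. We claim that
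\begin{equation}\label{order}
K^{S\setminus J}K^{S\cap J}R_\nu\equiv K^SR_\nu\pmod{\mathfrak s}.
\end{equation}
The difference is a sum of terms $\ad Z_1\cdots\ad Z_{k-1}R_\nu$, where one of the $Z$'s is $[K_i,K_j]$ with distinct $i,j\in S$, and the others are the $K_l$ with $l\in S\setminus\{i,j\}$. Follow a staircase in the blocks of $S$ ending at $\exp(\tau_1Z_1)\cdots\exp(\tau_{k-1}Z_{k-1})$, then a staircase in block $0$ ending at $\exp R_\nu$, and then the first one backwards. In the first and last parts $q=0$, and in the middle part $w$ is supported in $S\setminus\{i,j\}$. So the staircase is quiet, and \eqref{order} follows by differentiation.

Now decompose $\xi$ by means of \eqref{span}, and replace each $\sigma\in\mathfrak m_J$ attached to $S$ with
\[
\sigma-\sum_\nu\Lambda_{S\cap J,\nu}(\sigma)\,K^{S\cap J}R_\nu\in\mathfrak m_J .
\]
By \eqref{strip}, this element is annihilated by both functionals $\Lambda_{S\cap J,\nu}$. By \eqref{order}, we obtain the required formula up to a sum $\sum_{S,\nu}b_{S,\nu}K^SR_\nu$. For $S'\neq S$ in $\CC$, the set $S'\setminus J$ is not contained in $S$. Therefore \eqref{strip} gives $b_{S,\nu}=\Lambda_{S,\nu}(\xi)=0$.
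\end{proof}

\begin{lemma}\label{cancel}
Let $J_0\subset J$ with $|J|\leq C$, and let $\sigma\in\mathfrak m_J$ satisfy $\Lambda_{J_0,\nu}(\sigma)=0$ for $\nu=0,1$. Let $x_S$ be real numbers, indexed by the $S\in\CC$ with $S\cap J=J_0$, such that $\sum_Sx_S\varkappa_Sc_S=0$ in $\R^2$. Then
\[
\sum_Sx_SK^{S\setminus J}\sigma\in\mathfrak a .
\]
\end{lemma}

\begin{proof}
The solutions of two linear equations are spanned by solutions with at most three nonzero entries. So we may assume that $x_S\neq0$ only for $S$ in a subfamily $\CC'$ with at most three members. Let $U$ be the union of the sets $S\setminus J$ for $S\in\CC'$. Take $w\in\R^n$ supported in $U$ and such that
\begin{equation}\label{level}
w^{S\setminus J}=\tau x_S\quad\text{for all }S\in\CC'
\end{equation}
and some $\tau\in\R$. Then both polynomials $\psi_\nu=\sum_{S\in\CC'}\varkappa_Sc_{S,\nu}w^{S\setminus J}$ vanish at $w$.

Follow a staircase in the blocks of $U$ ending at $\Phi(w)$, then a staircase in the letters allowed in $\mathfrak m_J$ ending at $\exp\sigma$, and then the first one backwards. In the first and last parts $q=0$. In the middle part, the coordinates $w_i$ are constant for $i\in U$ and zero for $i\notin U\cup J$. Every $S\in\CC\setminus\CC'$ meets $U\cup J$ in at most $4C\leq k-2$ elements. Hence, in the middle part, $\phi_\nu$ has the same value and gradient as $w^{J_0}\psi_\nu$.

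By \eqref{mom}, the only momenta that can change are the $p_i$ with $i\in U$. Their total change is $\sum_\nu\partial_i\psi_\nu\,\Lambda_{J_0,\nu}(\sigma)=0$. For $i\in U$, the polynomial $w_i$ is frozen in the middle part, because block $i$ is at rest and $A_i=A_i'=0$. So the loop is good, and $\Ad_{\Phi(w)}\sigma\in\mathfrak a$.

As $k>3C$, each $S\in\CC'$ has an element $i_S\notin J$ that belongs to no other member of $\CC'$. Let the remaining $w_i$, $i\in U$, be arbitrary nonzero numbers, and solve \eqref{level} for the $w_{i_S}$. Then $\Ad_{\Phi(w)}\sigma$ becomes a Laurent polynomial in $\tau$ and the remaining $w_i$, with values in $\mathfrak a$. All its coefficients belong to $\mathfrak a$. The only monomials in $w$ that become multiples of the monomial $\tau$ are the $w^{S\setminus J}$ with $S\in\CC'$. So the coefficient of this monomial is $\sum_Sx_SK^{S\setminus J}\sigma$.
\end{proof}

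\begin{proof}[Proof of Theorem \ref{free}]
Let $g\in F$, and write $g=g_0\Phi(\bar w)$ with $w(g_0)=0$. Let $\gamma_0$ be the staircase of Lemma \ref{reach} for $g_0$, followed, for $i=1,\ldots,n$, by a staircase in block $i$ with end-point $\exp(\bar w_iK_i)$. Then $h=g[\gamma_0]^{-1}\in F_{>m}\subset M$.

For each $S\in\CC$, let $c_S$ and $h_S$ be given by Lemma \ref{run} for $\mu_\nu=\Lambda_{S,\nu}(h)$. Then
\[
h=\Big(\prod_{S\in\CC}h_S\Big)\exp\xi,
\]
where $\xi$ satisfies the hypothesis of Lemma \ref{dec}. Let $\sigma_{S,J}$ be the elements given by that lemma. None of these choices depends on the numbers $\varkappa_S$, on which we now impose two sets of homogeneous linear equations.

Along the second part of $\gamma_0$, the vector $q$ is constant and $w$ moves on $n$ lines parallel to the coordinate axes. On each line $\phi_0$ and $\phi_1$ are affine, and we require that they vanish there. These are at most $4n$ equations. By \eqref{mom}, they imply that all momenta vanish along $\gamma_0$. Moreover, we require that
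\[
\sum_{S\in\CC:\ S\cap J=J_0}\varkappa_Sc_{S,\nu}\,\sigma_{S,J}=0\qquad\text{for all }J_0\subset J,\ |J|\leq C,\ \nu=0,1 .
\]
These are $O(n^C)$ scalar equations. By \eqref{code}, there is a nonzero solution $\varkappa$ as soon as $n$ is large in terms of $s$.

For fixed $J_0\subset J$, expand the $\sigma_{S,J}$ with $S\cap J=J_0$ in a basis of the subspace of $\mathfrak m_J$ annihilated by $\Lambda_{J_0,0}$ and $\Lambda_{J_0,1}$. Applying Lemma \ref{cancel} to each basis vector, we obtain $\xi\in\mathfrak a$. So $h$ is the end-point of a good loop. This loop followed by $\gamma_0$ is admissible, ends at $g$, and satisfies the hypothesis of Lemma \ref{crit}. Finally, on $\mathfrak m$ we have $\lambda=\sum_{S,\nu}\varkappa_Sc_{S,\nu}\Lambda_{S,\nu}$. This is not zero, because the $\Lambda_{S,\nu}$ are linearly independent by Lemma \ref{run}.
\end{proof}

\section{Goh extremals in a group of rank 2}\label{S7}

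Admissible paths are the traces of horizontal curves in a group with two generators. This observation turns Theorem \ref{free} into Theorem \ref{T3}.

\begin{proof}[Proof of Theorem \ref{T3}]
Fix $r$ and $s$ as in Theorem \ref{free}, and write $Y(x)=\sum_{j=0}^{r-1}x^jY_j/j!$. The vectors $Y_0,\ldots,Y_{r-1}$ form a basis of $V$. Let $T$ be the derivation of $\f$ with $TY_j=Y_{j+1}$ for $j<r-1$ and $TY_{r-1}=0$, and let $\g=\f\rtimes\R T$. Giving degree $1$ to $T$ and degree $j+1$ to $Y_j$, we obtain a stratification of $\g$ with
\[
\g_1=\mathrm{span}\{T,Y_0\},\qquad\g_2=\R Y_1 .
\]
Let $G$ be the corresponding group. Its points are the products $g\exp(xT)$ with $g\in F$ and $x\in\R$, and we have $\Ad_{\exp(xT)}Y_0=Y(x)$.

Fix such a point. By Theorem \ref{free}, there is a plane curve $(x_1,x_2)$ such that the path $\gamma$ in \eqref{adm} ends at $g$ and is abnormal in $F$, with some covector $\lambda\neq0$. Prolong the plane curve by moving $x_1$ from $0$ to $x$ with $x_2$ constant. This does not move the lift $g(t)$ of $\gamma$. The curve
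\[
\tilde g(t)=g(t)\exp(x_1(t)T)
\]
ends at the given point. It is horizontal in $G$, since its left-trivialized velocity is $\dot x_1T+\dot x_2Y_0$.

Extend $\lambda$ to $\g$ by $\lambda(T)=0$. We have $\Ad_{\tilde g(t)}V=\Ad_{g(t)}V$, and this space is annihilated by $\lambda$. So \eqref{abn} holds for $X=Y_0$ and $X=Y_1$. Moreover,
\[
\lambda\big(\Ad_{\tilde g(t)}T\big)=\lambda\big(\Ad_{g(t)}T\big)=\int_0^t\lambda\big(\Ad_{g(\tau)}[\dot\gamma(\tau),T]\big)\,d\tau=0,
\]
because $[V,T]\subset V$. Hence $\tilde g$ is a Goh extremal.
\end{proof}

\end{document}
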